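\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sd}{\mathbin{\triangle}}

\title[Convergence in the Stefan problem with surface tension]{Convergence to equilibrium for finite-energy solutions of the Stefan problem with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove, in every dimension and for arbitrary finite-energy data, that a weak solution of the two-phase Stefan problem with surface tension converges to one fixed union of equal balls if its solid phase stays away from the wall of the container. We also find the exact range in which a sphere is stable in the energy space. In analytic containers of dimension at most seven, minimizing solutions converge even if they reach the wall.
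\end{abstract}
\maketitle

\section{Introduction}

We study the long-time behavior of the two-phase Stefan problem with surface tension for data that are neither smooth nor small.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded connected open set with smooth boundary. Denote the solid phase by $E(t)\subset\Omega$, the interface by $\Gamma(t)$, its mean curvature by $H$ (equal to $(n-1)/R$ for a ball of radius $R$), and the temperature by $v$. The problem reads
\begin{equation}\label{stefan}
\partial_t(v+\chi_E)=\Delta v\ \text{ in }\Omega,\qquad v=H\ \text{ on }\Gamma,\qquad \partial_nv=0\ \text{ on }\partial\Omega .
\end{equation}
The first equation contains both the heat equation and the Stefan condition. We call $u=v+\chi_E$ the enthalpy. With $P(E)$ the perimeter of $E$ in $\Omega$, the mass and the energy are
\[
M=\int_\Omega u,\qquad \E(v,E)=\frac12\int_\Omega v^2+P(E).
\]

\begin{definition}
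Let $v_0\in L^2(\Omega)$, $P(E_0)<\infty$ and $u_0=v_0+\chi_{E_0}$. A weak solution is a pair with $v\in L^2_{loc}([0,\infty);H^1(\Omega))$ and $\chi_E\in L^\infty(0,\infty;BV(\Omega))$ such that:
\begin{itemize}
\item[(W1)] $\int_\Omega(u(t)-u_0)\varphi=-\int_0^t\int_\Omega\nabla v\cdot\nabla\varphi$ for all $\varphi\in H^1(\Omega)$ and $t\ge0$, where $u=v+\chi_E$ a.e.;
\item[(W2)] for a.e. $t$ and all $X\in C^1(\overline\Omega;\R^n)$ tangent to $\partial\Omega$,
\[
\int_{\Omega\cap\partial^*E}\dv_TX\,d\Ha^{n-1}=\int_E\dv(vX);
\]
\item[(W3)] $\E(t)+\frac12\int_s^t\int_\Omega|\nabla v|^2\le\E(s)$ for $s=0$ and a.e. $s>0$, and a.e. $t>s$.
\end{itemize}
It is minimizing if, for a.e. $t$, the set $E(t)$ minimizes $F\mapsto\E(u(t)-\chi_F,F)$.
\end{definition}

Global classical solutions are weak solutions. Minimizing solutions go back to Luckhaus \cite{Lu}. They exist for all data, see Appendix~\ref{exist}.

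A steady state is a pair $\Sigma=(\lambda_*,E_*)$ with $\lambda_*$ constant that satisfies (W2). We write $u_\Sigma$ for its enthalpy and $\Gamma_*$ for its interface. We call $\Sigma$ \emph{regular} if $\Gamma_*$ is a smooth compact hypersurface that meets $\partial\Omega$ only along its own boundary, and orthogonally. We call $\Sigma$ \emph{spherical} if $E_*\Subset\Omega$ is a union of $N\ge0$ disjoint, possibly tangent, open balls of radius $R=(n-1)/\lambda_*$. For $N=0$ the constant $\lambda_*$ is arbitrary, and for $N\ge1$ we set
\[
\zeta=\frac1{|\Omega|}-\frac{n-1}{N|S_R|R^2}.
\]
Distances are measured by
\[
\dd(v,E;\Sigma)=\|v-\lambda_*\|_{L^2}+|E\sd E_*|+|P(E)-P(E_*)| .
\]

Had\v zi\'c \cite{Ha} proved that a single sphere with $\zeta>0$ is exponentially stable under perturbations that are small in a high-order Sobolev norm. Our first result removes the smallness, the regularity and the sign condition.

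\begin{theorem}\label{main}
Let $(v,E)$ be a weak solution such that $E(t)\subset K$ for a.e. large $t$, where $K\subset\Omega$ is compact. Then there is a spherical steady state $\Sigma$ such that, for a.e. $t\ge1$,
\begin{equation}\label{rate}
\|u(t)-u_\Sigma\|_{L^2}+|\E(t)-\E(\Sigma)|+\int_t^\infty\|\nabla v\|_{L^2}\,ds\le Ct^{-\gamma},
\end{equation}
with $\gamma=\gamma(n)>0$. As $t\to\infty$ outside a set of finite measure,
\begin{equation}\label{state}
\dd(v(t),E(t);\Sigma)+\|\nabla v(t)\|_{L^2}\to0,\qquad\Gamma(t)\to\Gamma_*\ \text{in Hausdorff distance}.
\end{equation}
The decay in \eqref{rate} is exponential if $N=0$, or if the balls have disjoint closures and $\zeta\ne0$.
\end{theorem}

The second result is the stability theorem in the energy space, with its exact range. It needs no confinement. We say that a solution has \emph{jumps at most $\delta$} if, for every $t_0\ge0$, $\limsup|E(s)\sd E(t)|\le\delta$ as $s,t\to t_0$ outside a fixed null subset of $(0,\infty)$. Here $E(0)=E_0$.

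\begin{theorem}\label{stab}
Let $\Sigma$ be a spherical steady state with $N=1$.
\begin{itemize}
\item[(a)] If $\zeta>0$, there is $\delta>0$ such that for every $\eps>0$ there is $\eps_0>0$ with the following property. All data with $\dd(v_0,E_0;\Sigma)<\eps_0$ admit a weak solution with jumps at most $\delta$. For each such solution there is a steady sphere $\bar\Sigma$ such that, for a.e. $t$,
\[
\dd(v(t),E(t);\Sigma)\le\eps,\qquad\dd(v(t),E(t);\bar\Sigma)\le C_1e^{-C_2t}.
\]
\item[(b)] If $\zeta\le0$, there are $\eps>0$ and data arbitrarily close to $\Sigma$, of the same mass, for which no weak solution satisfies $\dd(v(t),E(t);\Sigma)\le\eps$ for a.e. $t$.
\end{itemize}
\end{theorem}

If the interface reaches the wall, the limit need not be spherical: an equatorial disc in a ball is steady. Convergence nevertheless persists for minimizing solutions.

\begin{theorem}\label{wall}
Let $n\le7$ and let $\partial\Omega$ be real analytic. For every minimizing solution there are a regular steady state $\Sigma$ and $\gamma>0$ such that \eqref{rate} holds. If $\Gamma_*\neq\emptyset$, then \eqref{state} holds as well.
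\end{theorem}

{\bf Remark.} A restriction on jumps is necessary in Theorem~\ref{stab}(a). Take $\Sigma$ itself as datum, put $E(t)=\emptyset$ for $t>0$, and let $v$ solve the heat equation with initial value $u_\Sigma$. The energy changes at $t=0$ by $|B_R|(\frac12-\frac1R)$, so this is a weak solution if $R\le2$. This is compatible with $\zeta>0$.

{\bf Remark.} Our convergence takes place in a weaker topology than that of \cite{Ha}. We prove neither uniqueness nor eventual smoothness, and we do not claim that $\gamma$ is optimal. For solutions that are continuous in time, see the remark at the end of Section~\ref{sec:stab}.

\subsection{Notation}
Throughout, $k=n-1$, $q=2n$, $p=8n^2$ and $\omega_n=|B_1|$. We write $\mu$ for the restriction of $\Ha^k$ to $\Omega\cap\partial^*E$, $\Gamma\subset\overline\Omega$ for its support, and $\nu$ for the outer normal of $E$. Tangential operators carry a subscript $T$. The mean of $v$ over $\Omega$ is $\lambda$, and $\eta=\|\nabla v\|_{L^2}$. The norm of $H^1(\Omega)'$ is $\|\cdot\|_{-1}$, so (W1) gives $\|u(t)-u(s)\|_{-1}\le\int_s^t\eta$.

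We use two standard facts about interfaces with $H\in L^q(\mu)$, see \cite{Al,Si1}.

\emph{Allard's theorem.} There are $\delta_A,\gamma_A>0$ with the following property. If $x\in\Gamma$, $B_r(x)\subset\Omega$, $\mu(B_r(x))\le(1+\delta_A)\omega_kr^k$ and $r^{1-k/q}\|H\|_{L^q(\mu)}\le\delta_A$, then $\Gamma\cap B_{\gamma_Ar}(x)$ is a $C^{1,1/2}$ graph on which $|\nu(y)-\nu(z)|\le C(|y-z|/r)^{1/2}$. By Gr\"uter and Jost \cite{GJ}, if the first variation identity holds for all fields tangent to $\partial\Omega$, the same is true up to the wall for $x\in\Gamma\cap\partial\Omega$ and small $r$, with $\omega_k/2$ in place of $\omega_k$.

\emph{The Michael--Simon inequality.} For Lipschitz $w\ge0$ with compact support away from the wall,
\[
\|w\|_{L^{k/(k-1)}(\mu)}\le C\int(|\nabla_Tw|+|H|w)\,d\mu .
\]

\subsection{Previous work}
Instability of spheres for $\zeta<0$ is treated in \cite{HG}. Pr\"uss, Simonett and Zacher \cite{PSZ} proved stability and instability for strong solutions in $L^p$-Sobolev classes, for a more general model and under the strict versions of the stability conditions. They also obtained relative compactness of orbits, under a-priori bounds that exclude singularities. Strong solutions with boundary contact are studied in \cite{Ra}. Weak solutions were constructed in \cite{Lu,Ro}, and a global attractor in \cite{RSS}. We know of no earlier theorem on their convergence to an equilibrium.

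For the quasi-stationary (Mullins--Sekerka) problem on a flat torus, exponential convergence of weak solutions was proved in dimension two in \cite{JMPS} and in dimension three in \cite{JMOS}. The latter result concerns large tori and assumes that the limiting balls stay apart. These papers derive convergence from a quantitative Alexandrov inequality, and we follow that strategy. Such inequalities are known in all dimensions near one ball \cite{KM,FZ}. Julin and Niinikoski \cite{JN} showed that a surface whose mean curvature is nearly constant in $L^{n-1}$ is close to a union of equal spheres.

\subsection{Motivation, methods and plan of the paper}
The aim is a {\L}ojasiewicz inequality $\E(t)-\E(\infty)\le C\eta(t)^\beta$ with $\beta>1$. It makes $\eta$ integrable in time, which fixes the limit. There are two obstacles.

First, the energy only makes $H$ the trace of an $H^1$ function. The density estimates of Sch\"atzle \cite{Sc} then require $n\le3$. We use the heat equation to bound $v$ in every $L^p$, and combine this with a trace inequality derived from (W2) itself. The result is $H\in L^q(\mu)$ in all dimensions.

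Second, the limiting balls may touch. Nearby surfaces may then have thin necks and are not graphs. Proposition~\ref{geo} gives an exponent $\beta>1$ in this case too. We compare $E$ with the unions of the balls of radius $R/2$ that it contains. These are graphs, and a dilation centered at the contact points shows that the necks carry almost no additional area.

Section~\ref{sec:ap} contains the a-priori estimates and Section~\ref{sec:geo} the geometric inequality. The three theorems are proved in Sections~\ref{sec:conv}, \ref{sec:stab} and~\ref{sec:wall}.

\section{A-priori estimates}\label{sec:ap}

We shall use the interpolation inequality
\begin{equation}\label{interp}
\|w\|_{L^2}\le C\|w\|_{-1}^{1/5}\|w\|_{H^{1/4}}^{4/5}.
\end{equation}

\begin{lemma}[Bound on the enthalpy]\label{heat}
If (W1) and (W3) hold, then $\|u(t)\|_{L^p}+\|u(t)\|_{H^{1/4}}\le C$ for $t\ge1$, where $C$ depends only on $\Omega$ and on a bound for $\E(0)$. Moreover, $\|\chi_F\|_{H^{1/4}}$ is bounded in terms of $P(F)$.
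\end{lemma}
\begin{proof}
Let $S(\tau)$ be the Neumann heat semigroup and $G_\tau$ its kernel. For $\tau\le1$ one has $|\partial_\tau G_\tau(x,y)|\le C\tau^{-1-n/2}e^{-c|x-y|^2/\tau}$, see \cite[Ch.~6]{Ou}. Since $\int\partial_\tau G_\tau\,dy=0$,
\[
\Delta S(\tau)\chi_F(x)=\int_\Omega\partial_\tau G_\tau(x,y)(\chi_F(y)-\chi_F(x))\,dy .
\]
Also $\|\chi_F(\cdot+z)-\chi_F\|_{L^m(\R^n)}^m\le(P(F)+|\partial\Omega|)|z|$. Hence $\|\Delta S(\tau)\chi_F\|_{L^m}\le C\tau^{-1+1/(2m)}$ for every finite $m\geq1$. Taking $m=2$ and applying $S(\tau)$ once more gives $\|\Delta S(\tau)\chi_F\|_{H^{1/4}}\le C\tau^{-7/8}$. These bounds are integrable in $\tau$. The claims follow from Duhamel's formula for $\partial_tu=\Delta u-\Delta\chi_E$,
\[
u(t)=S(1)u(t-1)-\int_0^1\Delta S(\tau)\chi_{E(t-\tau)}\,d\tau,
\]
and from $\chi_F=S(1)\chi_F-\int_0^1\Delta S(\tau)\chi_F\,d\tau$.
\end{proof}

Fix $L$. We call a pair $(v,E)$ \emph{admissible} if it satisfies (W2), $\eta\le1$ and $P(E)+\|v\|_{L^p}\le L$. By Lemma~\ref{heat}, for a suitable $L$ a weak solution is admissible at a.e. time $t\ge1$ at which $\eta(t)\le1$.

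\begin{lemma}[Bound on the curvature]\label{curv}
For an admissible pair, $v$ has a trace $H$ on $\Gamma$, and $\int\dv_TX\,d\mu=\int HX\cdot\nu\,d\mu$ for all $X$ as in (W2). With constants depending only on $\Omega$ and $L$,
\begin{gather}
\|H\|_{L^q(\mu)}\le C,\qquad\|H-\lambda\|_{L^2(\mu)}\le C\eta,\label{Hbound}\\
cr^k\le\mu(B_r(x))\le Cr^k\qquad(x\in\Gamma,\ r\le1).\label{dens}
\end{gather}
\end{lemma}
\begin{proof}
\emph{Step 1: monotonicity.} Let $b(x,s)$ be the supremum of $|\int\dv_TX\,d\mu|$ over fields as in (W2) that are supported in $B_s(x)$ and satisfy $|X|\le s$, $|DX|\le1$. We claim that for $x\in\overline\Omega$ and $r\le R\le r_0(\Omega)$,
\begin{equation}\label{mono}
r^{-k}\mu(B_r(x))\le CR^{-k}\mu(B_{CR}(x))+C\int_r^{CR}s^{-n}b(x,s)\,ds .
\end{equation}
Let $\phi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $I(s)=\int\phi(|y-x|/s)\,d\mu(y)$. If $B_s(x)\subset\Omega$, let $Y=y-x$. If $x\in\partial\Omega$, let
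\[
Y=y-x-\big((\pi y-x)\cdot\mathbf n(\pi y)\big)\mathbf n(\pi y),
\]
where $\pi$ is the projection onto $\partial\Omega$ and $\mathbf n$ its normal. This field is tangent to $\partial\Omega$, vanishes at $x$, and satisfies $DY=\mathrm{Id}+O(|y-x|)$. In both cases the field $X=\phi(|y-x|/s)Y$ gives
\[
(1+Cs)sI'-(k-Cs)I\ge-Cb(x,s),\quad\text{hence}\quad(e^{C's}s^{-k}I)'\ge-Cs^{-n}b(x,s).
\]
Integrate this with center $x$ for radii below $\dist(x,\partial\Omega)$. For larger radii use the nearest boundary point as center; balls about the two centers are then comparable. This proves \eqref{mono}.

\emph{Step 2: a trace inequality.} By (W2), $b(x,s)\le C\int_{B_s(x)\cap\Omega}(|v|+|\nabla v|)$. Therefore
\[
\Theta(x):=\sup_{r>0}r^{-k}\mu(B_r(x))\le C+C\int_\Omega\frac{|v|+|\nabla v|}{|x-y|^{k}}\,dy .
\]
By Young's inequality, $\Theta$ is bounded in $L^m(\Omega)$ for $\frac1m=\frac12-\frac1{2n}$. The function $x\mapsto r^{-k}\mu(B_r(x))$ is at most $\Theta$ and has $L^1$ norm at most $Cr$. For $1\le\sigma<m$, its $L^\sigma$ norm is thus bounded by a positive power of $r$. It follows that
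\[
U(x):=\int\frac{d\mu(y)}{|x-y|^{k}}=k\int_0^\infty r^{-k}\mu(B_r(x))\frac{dr}r
\]
is bounded in $L^\sigma(\Omega)$. Smooth functions satisfy $|\varphi(y)|\le C\int_\Omega(|\varphi|+|\nabla\varphi|)|x-y|^{-k}dx$. Integrating in $\mu$ gives
\begin{equation}\label{trace}
\int|\varphi|\,d\mu\le C\int_\Omega(|\varphi|+|\nabla\varphi|)U\le C\|\varphi\|_{W^{1,\sigma'}(\Omega)} .
\end{equation}
Take $\frac1\sigma=\frac12-\frac1{4n}$, so that $\sigma'<2$. Approximating $v$ in $H^1\cap L^p$ by smooth functions defines its trace $H$ and justifies the Gauss--Green formula in (W2). The choice $\varphi=|v|^q$ gives $\int|H|^qd\mu\le C\|v\|_{H^1}\|v\|_{L^p}^{q-1}\le C$.

\emph{Step 3.} We now have $b(x,s)\le Cs\,\mu(B_s(x))^{1-1/q}$. For $\Theta_r=\sup_{s\ge r}s^{-k}\mu(B_s(x))$, inequality \eqref{mono} yields $\Theta_r\le C+C\Theta_r^{1-1/q}$, because $q>k$. So $\Theta\le C$, and the integral in \eqref{mono} is $O(R^{1-k/q})$. Letting $r\to0$ at points of density one, which are dense in $\Gamma$, gives the lower bound in \eqref{dens}.

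Since $\Theta$ is bounded, \eqref{trace} holds for every finite $\sigma$. Apply it to $\varphi=(v-\lambda)^2$ with $\sigma'$ close to $1$. The Sobolev and Poincar\'e inequalities then give the second bound in \eqref{Hbound}.
\end{proof}

\begin{lemma}\label{graph}
Let $(v_j,E_j)$ be admissible, with $|E_j\sd E_*|\to0$ and $P(E_j)\to P(E_*)$, where $\Sigma=(\lambda_*,E_*)$ is a steady state. Then $\Gamma_j\to\Gamma_*$ in Hausdorff distance. If $\Sigma$ is regular, then for large $j$ the $\Gamma_j$ are embedded hypersurfaces converging to $\Gamma_*$ in $C^{1,1/4}$.
\end{lemma}
\begin{proof}
By lower semicontinuity and convergence of the total masses, $\mu_j\rightharpoonup\mu_*$ on $\overline\Omega$. With \eqref{dens} this gives Hausdorff convergence; if $\Gamma_*$ is empty, so is $\Gamma_j$ for large $j$. If $\Sigma$ is regular, \eqref{Hbound} shows that for large $j$ the theorems of Allard and Gr\"uter--Jost apply on a fixed finite family of small balls covering $\Gamma_*$, with centers moved slightly onto $\Gamma_j$. The uniform $C^{1,1/2}$ bounds give the claim.
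\end{proof}

\begin{lemma}[Decay]\label{ode}
Assume (W1) and (W3). Let $1\le t_0<T\le\infty$ and $1<\beta\le2$. Suppose that $y=\E-\mathrm{const}$ satisfies $0\le y\le C\eta^\beta$ a.e. on $(t_0,T)$. Then
\[
\int_t^T\eta\le Cy(t)^{1-1/\beta}\qquad\text{for a.e. }t\in(t_0,T).
\]
If $T=\infty$, then $u(t)$ has a limit $u_\infty$ in $L^2$. The quantity $\|u(t)-u_\infty\|_{L^2}+y(t)+\int_t^\infty\eta$ decays exponentially if $\beta=2$, and like $t^{-\gamma(\beta)}$ if $\beta<2$.
\end{lemma}
\begin{proof}
After a change on a null set, $y$ is nonincreasing and $y'\le-\eta^2/2$ a.e. Where $y>0$ we get $(y^{1-1/\beta})'\le-c\eta$ and $y'\le-cy^{2/\beta}$. Where $y=0$ we have $\eta=0$ a.e. These inequalities can be integrated because $y$ is monotone. Finally, \eqref{interp} and Lemma~\ref{heat} give $\|u(t)-u(s)\|_{L^2}\le C(\int_s^t\eta)^{1/5}$.
\end{proof}

\section{Surfaces of almost constant mean curvature}\label{sec:geo}

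This section is purely geometric. Let $E\subset\R^n$ be a bounded set of positive volume with distributional mean curvature $H$. Constants depend only on $n$ and on a bound for $\operatorname{diam}E+P(E)+\|H\|_{L^q(\mu)}$. Here $\eta$ denotes any positive number with
\[
\int\big(|H-k|+|H-k|^k\big)\,d\mu\le\eta .
\]
We put $J(E)=P(E)-k|E|$, so that $J(B_1)=\omega_n$.

\begin{prop}\label{geo}
There is $\theta=\theta(n)>0$ such that, for $\eta$ small, there are $1\le N\le C$ points $a_i$ with $|a_i-a_j|\ge2-C\eta^\theta$ for $i\ne j$,
\[
\bigcup_iB_{1-C\eta^\theta}(a_i)\subset E\subset\bigcup_iB_{1+C\eta^\theta}(a_i),\qquad\text{and}\qquad|J(E)-N\omega_n|\le C\eta^{1+\theta}.
\]
\end{prop}

The new point is the last inequality. The inclusions are, for $C^2$ sets, the theorem of \cite{JN}, and Step~1 below follows that paper and Montiel and Ros \cite{MR}.

The bounds \eqref{dens} hold here by Step~3 of Lemma~\ref{curv}. We may therefore take $E$ open with $\partial E=\Gamma$. By Allard's theorem and elliptic regularity, near $\Ha^k$-a.e. point $\Gamma$ is a $W^{2,q}$ hypersurface with $E$ on one side. We call such points regular. For $y\in E$ let $d(y)=\dist(y,\Gamma)$. For regular $x$ let
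\[
\tau(x)=\sup\{t\ge0:B_t(x-t\nu(x))\subset E\}.
\]
The next lemma is proved in Appendix~\ref{lusin}.

\begin{lemma}\label{vol}
Let $A\subset\Gamma$ be a Borel set and $s\ge0$. The points $y\in E$ with $d(y)>s$ that have a nearest point of $\Gamma$ in $A$ form a set of volume at most
\[
\int_A\int_s^{\max(s,\tau(x))}(1-t)_+^k\,dt\,d\mu(x)+C\eta .
\]
\end{lemma}

We also need the standard expansion near a ball, cf.\ \cite{KM}. For a function $f$ on the unit sphere with mean $\bar f$, let $F_f=\{a+s\xi:|\xi|=1,\ 0\le s<1+f(\xi)\}$ and $\sigma_f(\varphi)=\frac d{ds}J(F_{f+s\varphi})|_{s=0}$. If $F_f$ is of class $C^1$ and has integrable mean curvature $H$, then $\sigma_f(\varphi)=\int(H-k)(1+f)^k\varphi\,d\xi$.

\begin{lemma}\label{near}
If $a$ is the barycenter of $F_f$ and $\|f\|_{W^{1,\infty}}$ is small, then
\[
|J(F_f)-\omega_n|\le C\|f\|_{H^1}^2\le C\sigma_f(f-2\bar f).
\]
\end{lemma}
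\begin{proof}
Expand $J(F_f)=\int(1+f)^{k-1}\sqrt{(1+f)^2+|\nabla f|^2}-\frac kn(1+f)^n\,d\xi$. This gives the first inequality, and
\[
\sigma_f(\varphi)=\int(\nabla f\cdot\nabla\varphi-kf\varphi)+O(\|f\|_{W^{1,\infty}}\|f\|_{H^1}\|\varphi\|_{H^1}).
\]
For $\varphi=f-2\bar f$, the main term is coercive on all spherical harmonics except those of degree one. The barycenter condition makes the component of degree one $O(\|f\|_{L^2}^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{geo}]
\emph{Step 1: the balls.} Testing the first variation with $X=x$, with the origin in $E$, gives
\begin{equation}\label{mink}
|P(E)-n|E||\le C\eta .
\end{equation}
Lemma~\ref{vol} with $A=\Gamma$ then implies
\begin{equation}\label{tau}
\int(1-\tau)_+^n\,d\mu\le C\eta,\qquad|\{d>s\}|\le|E|(1-s)^n+C\eta\quad(0\le s\le1).
\end{equation}
Let $r=\eta^{1/(2n)}$ and $\rho=r^{1/2}$. Then $\mu(\{\tau\le1-r\})\le C\eta^{1/2}$. As $P(E)\ge c$, the set $\{d>1-r\}$ is not empty. Choose a maximal $2\rho$-separated subset $\{a_1,\dots,a_N\}$ of it. The balls $B_\rho(a_i)$ are disjoint and lie in $\{d>1-r-\rho\}$. So \eqref{tau} gives $N\omega_n\le|E|+C\rho$.

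Let $O=\bigcup_iB_{1+2\rho}(a_i)$. If $\tau(x)>1-r$, then $O$ contains $x$ and every point of $E$ that has $x$ as a nearest point. By Lemma~\ref{vol},
\[
\mu(\R^n\setminus O)+|E\setminus O|\le C\eta^{1/2}.
\]
The lower density bound places $\Gamma$ within distance $Cr$ of $O$. A point of $E$ at a further distance $s$ from $O$ is the center of a ball of radius $s$ in $E\setminus O$, so $s\le Cr$. Thus $E\subset\bigcup_iB_{1+C\rho}(a_i)$.

Comparing volumes, $|B_1(a_i)\cap B_1(a_j)|\le C\rho$ for $i\ne j$. Hence $|a_i-a_j|\ge2-C\rho^{2/(n+1)}$. With $\eps=\eta^{1/(2n(n+1))}$ we have shown
\begin{equation}\label{incl}
\bigcup_iB_{1-C\eps}(a_i)\subset E\subset\bigcup_iB_{1+C\eps}(a_i),\qquad|a_i-a_j|\ge2-C\eps .
\end{equation}

\emph{Step 2: the comparison sets.} By \eqref{incl}, $E$ meets $\partial B_{1+C\eps}(a_i)$ only within boundedly many caps of radius $C\sqrt\eps$. A ball of radius $\frac12$ centered inside this sphere and protruding by $t$ contains a cap of radius $c\sqrt t$. If the ball lies in $E$, it follows that $t\le C\eps$. Hence $D=\{d\ge\frac12\}$ splits into compact sets $D_i$ with
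\[
B_{1/2-C\eps}(a_i)\subset D_i\subset B_{1/2+C\eps}(a_i).
\]
Put $E_i=D_i+B_{1/2}\subset E$. Replace $a_i$ by the barycenter of $E_i$, which moves it by $O(\eps)$.

Where a ball $B_{1/2}(z)$ with $z\in D_i$ leaves $B_{1-C\eps}(a_i)$, its boundary is a radial graph with slope $O(\sqrt\eps)$ and bounded Hessian. Taking the supremum over $z$, we find that $E_i=F_{f_i}$ with center $a_i$, where
\begin{equation}\label{semi}
|f_i|\le C\eps,\qquad|\nabla f_i|\le C\sqrt\eps,\qquad\nabla^2f_i\ge-C .
\end{equation}
Let $G_i\subset\Gamma\cap\partial E_i$ be the set of regular points with $x-\frac12\nu(x)\in D_i$, and let $G=\bigcup_iG_i$. The $G_i$ are disjoint, and the normals of $E$ and $E_i$ agree a.e. on $G_i$. We claim that
\begin{equation}\label{bad}
\mu(\Gamma\setminus G)+\sum_i\Ha^k(\partial E_i\setminus G_i)\le C\eta .
\end{equation}
The first term is bounded by \eqref{tau}, since $G=\{\tau\ge\frac12\}$.

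For the second, take $y\in\partial E_i\setminus G_i$ and $z\in D_i$ with $|y-z|=\frac12$. Put $y_t=z+2t(y-z)$ for $\frac14<t<\frac38$. Then $z$ is the unique point of $D$ nearest to $y_t$, at distance $t$. Suppose that $y_t$ had a nearest point $x\in G$ on $\Gamma$. As $d(y_t)<\frac12$, the point $y_t$ lies on the segment from $x$ to $z'=x-\frac12\nu(x)\in D$, and
\[
|y_t-z'|=\tfrac12-d(y_t)\le\dist(y_t,D).
\]
So $z'=z$ and $x=y\in G_i$, a contradiction. By Lemma~\ref{vol} with $A=\Gamma\setminus G$, the points $y_t$ fill a volume of at most $C\eta$.

For two such pairs $(y,z)$ and $(\tilde y,\tilde z)$ we have $|y-\tilde z|,|\tilde y-z|\ge\frac12$, which implies $(y-\tilde y)\cdot(z-\tilde z)\ge0$. Hence $|y_t-\tilde y_t|\ge\frac12|y-\tilde y|$. For fixed $t$, the points $y_t$ therefore cover an area of at least $2^{-k}\Ha^k(\partial E_i\setminus G_i)$ in the level set $\{\dist(\cdot,D)=t\}$. The coarea formula gives \eqref{bad}.

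The integer-valued function $w=\chi_E-\sum_i\chi_{E_i}$ has total variation at most $C\eta$, by \eqref{bad}. The Sobolev inequality yields
\begin{equation}\label{voldiff}
\Big||E|-\sum_i|E_i|\Big|\le\int|w|^{n/k}\le C\eta^{1+1/k}.
\end{equation}

\emph{Step 3: the curvature of $E_i$.} Mollify $f_i$ by averaging over rotations close to the identity. This gives smooth functions $f_i^j$ that satisfy \eqref{semi} and converge to $f_i$ uniformly. Their first and second derivatives converge a.e. to the pointwise derivatives of the semiconvex function $f_i$. The mean curvatures $H_i^j$ of the corresponding sets $E_i^j$ are bounded above by $C$.

On the directions of $G_i$ we have $H_i^j\to H$ a.e. Indeed, two functions that are twice differentiable a.e. have the same second derivatives a.e. on the set where they coincide. Dominated convergence and \eqref{bad} give
\[
\limsup_j\int_{\partial E_i^j}(H_i^j-k)_+\le C\eta .
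\]
On the other hand, by \eqref{mink}, \eqref{bad} and \eqref{voldiff},
\[
\sum_i\int_{\partial E_i^j}(H_i^j-k)(x-a_i)\cdot\nu=k\sum_i\big(P(E_i^j)-n|E_i^j|\big)=O(\eta)+o(1).
\]
Since $\frac12\le(x-a_i)\cdot\nu\le2$, we conclude that $\limsup_j\int|H_i^j-k|\le C\eta$.

Now let $j\to\infty$. We obtain $|\sigma_{f_i}(\varphi)|\le C\eta\|\varphi\|_\infty$ for Lipschitz $\varphi$, and Lemma~\ref{near} gives
\begin{equation}\label{Ji}
|J(E_i)-\omega_n|\le C\eps\eta .
\end{equation}
We also obtain $|\int_{\partial E_i}\dv_TX-k\int_{E_i}\dv X|\le C\eta\|X\|_\infty$ for $X\in C^1_c(\R^n;\R^n)$. The same bound holds for $E$, and $|\int w\dv X|\le C\eta\|X\|_\infty$. For functions $\Psi(x,\nu)$ put
\[
W(\Psi)=\int_\Gamma\Psi\,d\Ha^k-\sum_i\int_{\partial E_i}\Psi\,d\Ha^k .
\]
We have shown that
\begin{equation}\label{W}
|W(\dv_TX)|\le C\eta\|X\|_\infty .
\end{equation}

\emph{Step 4: the area of the necks.} Let $\mathcal Z$ be the set of midpoints $z=\frac12(a_i+a_j)$ with $i\ne j$ and $|a_i-a_j|\le2.1$. By the parallelogram law they are at least $\frac12$ apart. Let $s=\eps^{1/4}$. By the same law, outside $\bigcup_{\mathcal Z}B_{s/4}(z)$ the shells $\{||x-a_i|-1|\le C\eps\}$ are at least $cs^2$ apart. These shells cover $\Gamma$.

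Let $x\in\Gamma$ lie in the $i$-th shell and outside these balls, and let $\ell=s^3$. Then $B_\ell(x)$ meets no other shell. By \eqref{semi} and \eqref{bad},
\[
\mu(B_\ell(x))\le\Ha^k(\partial E_i\cap B_\ell(x))+C\eta\le(1+o(1))\omega_k\ell^k\qquad(\eta\to0).
\]
So Allard's theorem applies at scale $\ell$. By \eqref{dens} and \eqref{bad}, there is a point of $G_i$ within distance $C\eta^{1/k}\le C\eps\ell$ of $x$. The normal there is radial up to $O(\sqrt\eps)$, and hence so is $\nu(x)$.

Consider the directions $\xi$ with $a_i+\xi\notin\bigcup_{\mathcal Z}B_{s/3}(z)$. The radial segment across the shell starts in $E$ and ends outside $E$, and each of its crossings with $\Gamma$ is transversal and outward. So there is exactly one crossing. Over these directions, $\Gamma$ is therefore the radial graph of a function $1+\tilde f_i$ with $|\tilde f_i|\le C\eps$ and $|\nabla\tilde f_i|\le C\sqrt\eps$. By \eqref{bad}, $(\tilde f_i,\nabla\tilde f_i)=(f_i,\nabla f_i)$ outside a set of measure $C\eta$.

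With the cutoff $\phi$ of Lemma~\ref{curv}, set
\[
X=\sum_{z\in\mathcal Z}\phi(|x-z|/s)(x-z),\qquad\Psi=k-\dv_TX .
\]
The function $\Psi$ vanishes on each $B_{s/2}(z)$. It is bounded, and Lipschitz with constant $C/s$ in $x$ and $C$ in $\nu$. Comparing the graphs of $\tilde f_i$ and $f_i$ gives $|W(\Psi)|\le C(\eps/s+\sqrt\eps)\eta$. Since $\|X\|_\infty\le s$, \eqref{W} yields
\[
k\Big|P(E)-\sum_iP(E_i)\Big|=|W(\Psi)+W(\dv_TX)|\le C\eps^{1/4}\eta .
\]
Together with \eqref{voldiff} and \eqref{Ji}, this proves the proposition with $\theta=1/(8n(n+1))$.
\end{proof}

\section{Convergence to spheres}\label{sec:conv}

Since $M=\lambda|\Omega|+|E|$, the energy can be written as
\begin{equation}\label{split}
\E=\tfrac12\|v-\lambda\|_{L^2}^2+\big(P(E)-\lambda|E|\big)+\lambda M-\tfrac12|\Omega|\lambda^2 .
\end{equation}
The first term is $O(\eta^2)$. For $N\ge1$ and $r>0$ define
\[
g_N(r)=N\omega_nr^k+\frac{kM}r-\frac{k^2|\Omega|}{2r^2},\qquad\psi_N(r)=\frac kr+\frac{N\omega_nr^n-M}{|\Omega|}.
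\]
Then $g_N'=k|\Omega|r^{-2}\psi_N$ and $\psi_N''>0$. The radius $R$ of a spherical steady state with $N$ balls and mass $M$ is a zero of $\psi_N$. Its energy is $g_N(R)$, and $\psi_N'(R)=N|S_R|\zeta$.

\begin{lemma}\label{loj}
Let $(v,E)$ be admissible, and assume one of the following.
\begin{itemize}
\item[(a)] $|E|>0$, $E\subset K$ and $\eta$ is small. Put $\beta=1+\theta$.
\item[(b)] $\dd(v,E;\Sigma)$ is small, where $\Sigma$ is a spherical steady state with $N\ge1$ balls whose closures are disjoint. Put $\beta=2$.
\end{itemize}
Then $r=k/\lambda\in[1/C,C]$ and
\begin{equation}\label{red}
|\E-g_N(r)|\le C\eta^\beta,\qquad|\psi_N(r)|\le C\eta,
\end{equation}
where in case (a) $N$ is some integer in $[1,C]$. Every sequence of such pairs with $\eta\to0$ has a subsequence converging in $\dd$ to a spherical steady state with $N\geq1$.
\end{lemma}
\begin{proof}
In both cases $E\Subset\Omega$; in case (b) this follows from Lemma~\ref{graph}. The field $X=x$, cut off near the wall, and \eqref{Hbound} give
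\begin{equation}\label{mink2}
kP(E)=n\lambda|E|+O(\eta).
\end{equation}
In case (a), $P(E)\ge c$ by \eqref{dens}, so $\lambda\ge c$. In case (b), $\lambda$ is close to $\lambda_*>0$.

The set $E/r$ has mean curvature $k+r(H-\lambda)$. By \eqref{Hbound},
\[
\int|H-\lambda|^k\,d\mu\le\|H-\lambda\|_{L^2(\mu)}\big\||H-\lambda|^{k-1}\big\|_{L^2(\mu)}\le C\eta .
\]
In case (a) we can thus apply Proposition~\ref{geo} to $E/r$. In case (b), Lemma~\ref{graph} shows that $E/r$ consists of $N$ sets $F_f$, centered at their barycenters, with $f$ small in $C^1$. Lemma~\ref{near} then gives $\|f\|_{H^1}\le C\eta$ and $|J(F_f)-\omega_n|\le C\eta^2$. In both cases
\[
P(E)-\lambda|E|=N\omega_nr^k+O(\eta^\beta).
\]
With \eqref{split} this is the first bound. With \eqref{mink2} it gives $|E|=N\omega_nr^n+O(\eta)$, which is the second. The last claim follows from these formulas for $|E|$ and $P(E)$, together with the inclusions of Proposition~\ref{geo} or the bound on $f$.
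\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The mass $M$ is constant by (W1). Each $\psi_N$ has at most two zeros, each of order at most two. If \eqref{red} holds and $\eta$ is small, there is thus a zero $R$ with $|r-R|\le C\eta^{1/2}$, and $|g_N(r)-g_N(R)|\le C\eta^{3/2}$. Near a simple zero these bounds improve to $C\eta$ and $C\eta^2$. If $E=\emptyset$, then $\E=M^2/(2|\Omega|)+O(\eta^2)$.

Consequently there is a \emph{finite} set $\mathcal C\subset\R$ such that $\dist(\E(t),\mathcal C)\le C\eta(t)^{1+\theta}$ for a.e. large $t$. For small $\eta(t)$ this is Lemma~\ref{loj}(a), and otherwise it is trivial.

The energy decreases to a limit $\E_\infty$, and $\int_0^\infty\eta^2<\infty$. Hence $\E_\infty\in\mathcal C$, and for a.e. large $t$
\[
0\le\E(t)-\E_\infty\le C\eta(t)^{1+\theta}.
\]
Lemma~\ref{ode} gives a limit $u_\infty$ and the algebraic rate.

Let $t_j\to\infty$ be admissible times with $\eta(t_j)\to0$. By Lemma~\ref{loj}, or trivially if $E(t_j)=\emptyset$, a subsequence of the states converges in $\dd$ to a spherical steady state $\Sigma$. Then $u_\Sigma=u_\infty$ and $\E(\Sigma)=\E_\infty$, which proves \eqref{rate}. As $\lambda_*$ is the value of $u_\infty$ near the wall, $\Sigma$ does not depend on the sequence. Since $\eta(t)\to0$ outside a set of finite measure, Lemma~\ref{graph} gives \eqref{state}.

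The same argument shows that $\dd(v(t),E(t);\Sigma)$ is small whenever $t$ is large and $\eta(t)$ is small. If $N=0$, then $E(t)=\emptyset$ at such times, by \eqref{dens}. If the closed balls are disjoint and $\zeta\ne0$, then Lemma~\ref{loj}(b) applies near a simple zero of $\psi_N$. In either case $\E(t)-\E_\infty\le C\eta(t)^2$ for a.e. large $t$, and Lemma~\ref{ode} gives exponential decay.
\end{proof}

\section{Asymptotic stability in the energy space}\label{sec:stab}

Let $B=B_R(a)\Subset\Omega$ be the ball of $\Sigma$. We begin with its well-known local minimality.

\begin{lemma}\label{iso}
There is $\delta_0>0$ such that $P(F)\ge|S_\rho|$ whenever $|F\sd B|\le\delta_0$ and $|F|=|B_\rho|$.
\end{lemma}
\begin{proof}
Fix $R<r_1<r_2<\dist(a,\partial\Omega)$ and let $m(r)=|F\setminus B_r(a)|\le\delta_0$ for $r\in(r_1,r_2)$. By the relative isoperimetric inequality, the perimeter of $F$ in $\Omega\setminus\overline{B_r(a)}$ is at least $2c\,m(r)^{k/n}$.

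If $-m'>cm^{k/n}$ a.e. on $(r_1,r_2)$, then $\delta_0^{1/n}\ge c(r_2-r_1)/n$, which is false for small $\delta_0$. So there is a set of radii of positive measure on which $\Ha^k(F\cap\partial B_r(a))=-m'\le cm^{k/n}$. For a.e. such radius, the isoperimetric inequality gives
\[
P(F)\ge P(F\cap B_r(a))+cm^{k/n}\ge|S_\rho|-Cm+cm^{k/n}\ge|S_\rho|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}]
Let $h(\rho)=|S_\rho|+(M-|B_\rho|)^2/(2|\Omega|)$. This is the energy of a ball with constant temperature and mass $M$, and $h'=|S_\rho|\psi_1$.

(a) For $M$ close to the mass of $\Sigma$, the function $\psi_1$ has a simple zero $R_M$ near $R$. Moreover $h(\rho)-h(R_M)\ge c(\rho-R_M)^2$ on a fixed neighborhood of $R$. Choose $\delta\le\delta_0/3$ so that $\rho$ lies in this neighborhood whenever $|E\sd B|\le3\delta$ and $|E|=|B_\rho|$. For such $E$,
\[
y:=\E-h(R_M)=\tfrac12\|v-\lambda\|_{L^2}^2+\big(P(E)-|S_\rho|\big)+\big(h(\rho)-h(R_M)\big)
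\]
is a sum of nonnegative terms. If $y\le1$, it follows that $\|v-k/R_M\|_{L^2}+|P(E)-|S_{R_M}||\le C\sqrt y$. Let $\Sigma'=(k/R_M,B')$ be any steady sphere of radius $R_M$. Applying \eqref{interp} to $\chi_E-\chi_{B'}=(u-u_{\Sigma'})-(v-k/R_M)$, we obtain
\begin{equation}\label{coerc}
\dd(v,E;\Sigma')\le C\big(\sqrt y+\|u-u_{\Sigma'}\|_{-1}\big)^{2/5}.
\end{equation}

Consider a weak solution with jumps at most $\delta$, and let $\sigma>0$ be small. Let $(0,T)$ be the largest interval on which
\[
|E(t)\sd B|\le3\delta\ \text{ a.e.},\qquad\|u(t)-u_0\|_{-1}\le\sigma .
\]
Then $T>0$. On $(0,T)$ we have $0\le y\le C\eps_0$, and \eqref{coerc} with $B'=B_{R_M}(a)$ gives
\[
\dd(v,E;\Sigma)\le C(\sqrt{\eps_0}+\sigma)^{2/5}.
\]
Fix $\sigma$ so that, for $\sqrt{\eps_0}\le\sigma$, this is less than $\min(\eps,\delta/2)$ and small enough for Lemma~\ref{loj}(b). That lemma gives $y\le C\eta^2$ a.e. on $(1,T)$; where $\eta>1$ this is trivial. By (W3) on $(0,\min(1,T))$ and Lemma~\ref{ode} afterwards,
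\[
\int_0^T\eta\le C\sqrt{\eps_0}\le\sigma/2
\]
if $\eps_0$ is small. If $T$ were finite, the bound on the jumps and the continuity of $u$ would extend both defining inequalities beyond $T$. So $T=\infty$.

By Lemma~\ref{ode}, $y(t)$ and $\|u(t)-u_\infty\|_{L^2}$ decay exponentially. By Lemma~\ref{loj}, $u_\infty=u_{\bar\Sigma}$ for a steady sphere $\bar\Sigma$ of radius $R_M$. Now \eqref{coerc} with $\Sigma'=\bar\Sigma$ gives the exponential decay of $\dd$.

For existence, take the pair given by Proposition~\ref{ex} under the constraint $|F\sd B|\le3\delta$. It satisfies (W1) and (W3). It satisfies (W2) a.e. on $(0,T)$, where the constraint is inactive. The argument above applies, with the constraint replacing the bound on the jumps. It gives $T=\infty$ and $|E(t)\sd B|\le\delta/2$ a.e. So the pair is a weak solution with jumps at most $\delta$.

(b) Let $M$ be the mass of $\Sigma$. Then $\psi_1(R)=0$, $\psi_1'(R)\le0$ and $\psi_1''>0$. So $\psi_1>0$ on $(0,R)$, and $h(\rho)<h(R)$ for $\rho<R$. Take as datum $B_\rho(a)$, with $\rho<R$ close to $R$, and the constant temperature that gives mass $M$.

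Suppose that a weak solution stays within a small distance $\eps$ of $\Sigma$. Apply Lemma~\ref{loj}(b) at times $t_j\to\infty$ with $\eta(t_j)\to0$. Since $R$ is an isolated zero of $\psi_1$, we get $\E(t_j)\to g_1(R)=h(R)>\E(0)$. This contradicts (W3).
\end{proof}

{\bf Remark.} In Theorem~\ref{main}, suppose that the closed balls are disjoint and that $t\mapsto\chi_{E(t)}$ is continuous in $L^1$, as it is for a classical solution. Then $\dd(v(t),E(t);\Sigma)$ decays for a.e. $t$, algebraically or exponentially according to \eqref{rate}.

To see this, apply Lemma~\ref{iso} in slightly larger disjoint balls, and the relative isoperimetric inequality outside them. For $|F\sd E_*|$ small this gives
\[
P(F)-\lambda_*|F|\ge P(E_*)-\lambda_*|E_*|-\tfrac14|F\sd E_*|,
\]
that is, $\E(u_\Sigma-\chi_F,F)\ge\E(\Sigma)+\frac14|F\sd E_*|$. Hence
\[
|E(t)\sd E_*|\le C\big(|\E(t)-\E(\Sigma)|+\|u(t)-u_\Sigma\|_{L^2}\big)
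\]
as long as the left side is below a fixed constant. By continuity and \eqref{state}, this is the case for all large $t$. The bound on $v=u-\chi_E$ follows, and then the bound on the perimeter follows from that on the energy.

\section{Contact with the wall}\label{sec:wall}

The next lemma is an instance of Simon's reduction method \cite{Si2}.

\begin{lemma}\label{LS}
Let $\partial\Omega$ be analytic and let $\Sigma$ be a regular steady state. There is $\beta\in(1,2]$ such that $|\E(v,E)-\E(\Sigma)|\le C\eta^\beta$ for all admissible pairs that have the mass of $\Sigma$ and for which $\dd(v,E;\Sigma)$ is small.
\end{lemma}
\begin{proof}
If $\Gamma_*=\emptyset$, then $E=E_*$ by \eqref{dens}, and $\beta=2$ works. So let $\Gamma_*\ne\emptyset$.

Let $-\Delta\varrho=1$ in $\Omega$ and $\varrho=0$ on $\partial\Omega$. Then $\varrho$ is analytic near $\overline\Omega$ by \cite{MN}, and $\nabla\varrho\ne0$ on $\partial\Omega$. Take a continuous field tangent to $\partial\Omega$ and equal to $\nu$ on $\Gamma_*$, and approximate it uniformly by a polynomial field $Y_0$. For large $\Lambda$, the field
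\[
Y=Y_0-\frac{Y_0\cdot\nabla\varrho}{|\nabla\varrho|^2+\Lambda\varrho^2}\nabla\varrho
\]
is analytic, tangent to $\partial\Omega$, and satisfies $Y\cdot\nu>0$ on $\Gamma_*$. Let $\Phi_s$ be its flow. By Lemma~\ref{graph}, $E$ is the set $E_f$ with interface $\{\Phi_{f(x)}(x):x\in\Gamma_*\}$, where $f$ is small in $C^{1,1/4}(\Gamma_*)$.

For $U=(f,\lambda-\lambda_*)$ define
\[
\mathcal G(U)=P(E_f)-\lambda|E_f|+\lambda M-\tfrac12|\Omega|\lambda^2=\int_{\Gamma_*}A(x,f,\nabla f,\lambda).
\]
The integrand is smooth in $x$, and analytic in the other variables uniformly in $x$. Its Hessian in $\nabla f$ at $U=0$ is $(Y\cdot\nu)^2\mathrm{Id}$. Let $\mathbb H=H^1(\Gamma_*)\times\R$. At the pair $(v,E)$ we have $\partial_\lambda\mathcal G=M-|E|-\lambda|\Omega|=0$. Testing (W2) with multiples of $Y$ and using \eqref{Hbound} gives $\|D\mathcal G(U)\|_{\mathbb H'}\le C\eta$. In the same way $D\mathcal G(0)=0$.

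The Hessian $Q=D^2\mathcal G(0):\mathbb H\to\mathbb H'$ is symmetric and Fredholm, and its kernel consists of smooth functions. Let $\Pi$ be the $L^2$-projection onto this kernel. Then $Q+\Pi$ is invertible. By Schauder theory for the conormal problem, it also maps $C^{1,1/4}\times\R$ isomorphically onto the space of functionals
\[
(\varphi,c)\mapsto\int_{\Gamma_*}(F\cdot\nabla\varphi+F_0\varphi)+bc,\qquad F,F_0\in C^{0,1/4},\ b\in\R .
\]
Between these H\"older spaces, $\mathcal N=D\mathcal G+\Pi$ therefore has an analytic local inverse $\Xi$. The function $g=\mathcal G\circ\Xi$ is analytic near $0$ in $\ker Q$.

Put $z=\Pi U$, so that $\mathcal N(U)-\mathcal N(\Xi z)=D\mathcal G(U)$. Along the segment from $U$ to $\Xi z$, the Hessian $D^2\mathcal G$ is close to $Q$ as an operator $\mathbb H\to\mathbb H'$. Hence $\|U-\Xi z\|_{\mathbb H}\le C\eta$. It follows that $|\mathcal G(U)-g(z)|\le C\eta^2$ and $|\nabla g(z)|\le C\eta$. {\L}ojasiewicz's inequality for the analytic function $g$ states that $|g(z)-g(0)|\le C|\nabla g(z)|^\beta$ near $0$, for some $\beta\in(1,2]$. Since $g(0)=\E(\Sigma)$, the lemma follows from \eqref{split}.
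\end{proof}

\begin{proof}[Proof of Theorem~\ref{wall}]
Take times $t_j\to\infty$ with $\eta(t_j)\to0$, outside the null set where the defining properties fail. Along a subsequence, $v(t_j)\to\lambda_*$ in $H^1$ and $E(t_j)\to E_*$ in $L^1$. Comparing $E(t_j)$ with $E_*$ shows that the perimeters converge. So the states converge in $\dd$ to $\Sigma=(\lambda_*,E_*)$, and $\E(\Sigma)=\E_\infty:=\lim\E(t)$. By Reshetnyak's continuity theorem, $\Sigma$ is a steady state.

Minimality also passes to the limit, and gives
\[
P(E_*)\le P(F)+(|\lambda_*|+\tfrac12)|F\sd E_*|\qquad\text{for all }F\subset\Omega .
\]
For $n\le7$, a set with this property has a $C^{1,\alpha}$ interface up to the wall, meeting it orthogonally \cite{Gr,GJ,DPM}. (Its blow-ups are minimizing cones, after even reflection at the wall, and these are flat.) As $H=\lambda_*$, the interface is smooth by Schauder theory. Thus $\Sigma$ is regular.

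By a diagonal argument, the set $\mathcal S$ of all such limits is compact for $\dd$. Cover it by finitely many of the neighborhoods given by Lemma~\ref{LS}, and let $\beta$ be the smallest exponent. For large $t$ and small $\eta(t)$, the state lies in one of these neighborhoods. Hence $0\le\E(t)-\E_\infty\le C\eta(t)^\beta$ for a.e. large $t$, and Lemma~\ref{ode} gives \eqref{rate} for every $\Sigma\in\mathcal S$.

All elements of $\mathcal S$ have the same enthalpy. A steady state with nonempty interface is determined by its enthalpy. In that case $\mathcal S$ is a single point, and \eqref{state} follows as before.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{vol}}\label{lusin}

The main point is that a null subset of $\Gamma$ is the nearest-point projection only of a null subset of $E$. For Lusin properties of this kind see Santilli \cite{Sa} and Menne \cite{Me}, and for the case of constant curvature see \cite{DM}. We give a direct proof for $H\in L^q$.

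Fix $\rho>0$. Let $\mathcal T$ be the set of pairs $(x,\nu)$ with $x\in\Gamma$, $|\nu|=1$ and $B_\rho(x-\rho\nu)\cap\Gamma=\emptyset$. We claim that for $(x_1,\nu_1),(x_2,\nu_2)\in\mathcal T$ with $|x_1-x_2|\le r$, $r$ small, and $\alpha:=|\nu_1-\nu_2|\le1$,
\begin{equation}\label{wedge}
\alpha\le Cr/\rho+Cr^{1-k/q}\|H\|_{L^q(B_{10r}(x_1),\mu)} .
\end{equation}

Rescale and rotate so that $r=1$, $x_1=0$, $\nu_1=e_n$ and $\nu_2=\cos\vartheta\,e_n-\sin\vartheta\,e_1$, where $\alpha\le\vartheta\le\pi/3$. In the new scale, $b=1/\rho$ and $m=\|H\|_{L^q(B_{10},\mu)}$ are small. Write $x=(x',x^n)$. On $\Gamma\cap B_{10}$ we have $(x-x_j)\cdot\nu_j\ge-Cb$ for $j=1,2$. Therefore
\[
x^n+C_0b\ge\alpha(x^1-1)_+\qquad\text{on }\Gamma\cap B_{10}.
\]
Let $s=|x'-3e_1|$ and $g(s)=c_0(1-s^2/16)_+^\Lambda$. Choose $\Lambda$ so large that $g''\ge2k|g'|/s$ on $[1,4]$, and then $c_0$ small. Put
\[
\Phi=\alpha g(s)-x^n-C_0b .
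\]
On $\Gamma\cap B_{10}$ we have $\Phi\le c_0$, and $\Phi>0$ only where $1<s<4$ and $|x^n|\le1$.

At such a point let $\nu'$ be the horizontal part of the normal. If $|\nu'|^2\le\frac12$, then $\dv_T\nabla\Phi\ge0$ by the choice of $\Lambda$. Otherwise $|\nabla_T\Phi|\ge\frac12$ and $|D^2\Phi|\le Cc_0$. In both cases $\dv_T\nabla\Phi\ge-|\nabla_T\Phi|^2$. For $t\ge0$ let $w=(\Phi-t)_+$ on $\Gamma\cap B_{10}$ and $V(t)=\mu(\{w>0\})$. Testing the first variation with $w\nabla\Phi$ gives
\[
\int|\nabla_Tw|^2d\mu\le C\int|H|w\,d\mu\le CmV^{1/2-1/q}\|w\|_{L^2}.
\]
The Michael--Simon inequality for $w^2$, with the curvature term absorbed since $m$ is small, gives $\|w\|_{L^2}\le CV^{1/k}\|\nabla_Tw\|_{L^2}$. Hence
\[
\int_t^\infty V=\int w\,d\mu\le CmV(t)^{1+2/k-1/q}.
\]
The exponent exceeds one and $V\le C$, so $V(t)=0$ for $t\ge Cm$. Thus $\Phi(0)\le Cm$, which is \eqref{wedge}.

Let $\tilde\mu=(1+|H|^q)\mu$. By \eqref{dens} and \eqref{wedge},
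\[
r+\alpha\le C_\rho\,\tilde\mu(B_{10r}(x_1))^{1/k}.
\]
Let $Z\subset\Gamma$ be $\Ha^k$-null, and let $O\supset Z$ be open. Every $z\in Z$ has arbitrarily small radii with $\tilde\mu(B_{105r}(z))\le105^n\tilde\mu(B_r(z))$; otherwise the lower density bound would fail. Vitali's lemma selects disjoint balls $B_j\subset O$ of this kind whose fivefold enlargements cover $Z$.

The pairs in $\mathcal T$ with $x\in5B_j$ split into boundedly many sets of diameter at most $C_\rho\tilde\mu(B_j)^{1/k}$. The $k$-th powers of all these diameters sum to at most $C_\rho\tilde\mu(O)$, which is arbitrarily small. Hence $\{(x,\nu)\in\mathcal T:x\in Z\}$ is $\Ha^k$-null, and the corresponding points $x-t\nu$ form a Lebesgue null set. Letting $\rho\to0$ proves the main point.

We may therefore assume that $A$ consists of regular points at which $\nu\in W^{1,q}$ is differentiable and $\dv_T\nu=H$. Such a set is a countable union of sets on which $\nu$ is Lipschitz. The points in question are $x-t\nu(x)$ with $x\in A$ and $s<t\le\tau(x)$. There the principal curvatures satisfy $\kappa_i\le1/t$, so the Jacobian is
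\[
\prod_i(1-t\kappa_i)\le(1-tH/k)_+^k\le(1-t)_+^k+C\big(|H-k|+|H-k|^k\big).
\]
The area formula completes the proof.\qed

\section{Construction of weak solutions}\label{exist}

We adapt the scheme of Luckhaus \cite{Lu}, viewed as a gradient flow as in \cite{RS}, in order to obtain (W3) and to allow a constraint.

\begin{prop}\label{ex}
Let $\mathcal A$ be the class of all subsets of $\Omega$ of finite perimeter, or the class of those with $|F\sd B|\le b$. Let $v_0\in L^2(\Omega)$ and $E_0\in\mathcal A$. There is a pair satisfying (W1) and (W3) such that $E(t)$ minimizes $\E(u(t)-\chi_F,F)$ over $\mathcal A$ for a.e. $t$. In the first case (W2) holds for a.e. $t$. In the second it holds for a.e. $t$ with $|E(t)\sd B|<b$.
\end{prop}
\begin{proof}
For $w$ of mean zero let $\|w\|_*=\|\nabla\Delta^{-1}w\|_{L^2}$, with Neumann conditions. Given $h>0$, let $(u_j,E_j)$ minimize
\[
\E(u-\chi_F,F)+\frac1{2h}\|u-u_{j-1}\|_*^2
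\]
over $F\in\mathcal A$ and $u\in L^2$ of mass $M$. Put $v_j=u_j-\chi_{E_j}$. Varying $u$ gives $v_j\in H^1$ and $u_j-u_{j-1}=h\Delta v_j$ weakly, with Neumann conditions. Comparing with the previous step gives
\[
\E(v_j,E_j)+\tfrac h2\|\nabla v_j\|_{L^2}^2\le\E(v_{j-1},E_{j-1}).
\]
If the constraint is inactive, move $E_j$ to $F_s$ by the flow of a tangent field $X$, and add a constant to $v_j$ to preserve the mass. Since $\|\chi_{F_s}-\chi_{E_j}\|_{-1}=O(s)$, the functional changes by
\[
P(F_s)-P(E_j)-\int v_j(\chi_{F_s}-\chi_{E_j})+O(s^2).
\]
So $(v_j,E_j)$ satisfies (W2).

The piecewise constant interpolants $u^h$ are bounded in $L^\infty L^2\cap L^2_{loc}H^{1/4}$, and $\|u^h(t)-u^h(s)\|_{-1}\le C(|t-s|+h)^{1/2}$. By the Arzel\`a--Ascoli theorem and \eqref{interp}, a subsequence converges to some $u$, in $\|\cdot\|_{-1}$ for every $t$ and in $L^2$ for a.e. $t$. The function $m(u)=\min_{F\in\mathcal A}\E(u-\chi_F,F)$ is continuous on $L^2$. Hence $\E^h(t)=m(u^h(t))\to m(u(t))$ for a.e. $t$.

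By Fatou's lemma, for a.e. $t$ there is a subsequence along which $\|\nabla v^h(t)\|_{L^2}$ is bounded. Any such subsequence has a cluster point $(v(t),E(t))$ with $v(t)\in H^1$. By lower semicontinuity, $E(t)$ is a minimizer and the perimeters converge. Reshetnyak's theorem then gives (W2) if the constraint is inactive at $E(t)$.

Two decompositions $u(t)=v+\chi_E$ with $v\in H^1$ differ by an integer-valued $H^1$ function, hence by a constant. So the cluster point is uniquely and measurably determined by $u(t)$, unless both $\emptyset$ and $\Omega$ are minimizers of this form; in that case we choose $\emptyset$. Consequently, for each $\Lambda$ and a.e. $t$,
\[
\mathbf 1_{\{\|\nabla v^h(t)\|_{L^2}\le\Lambda\}}\,\|(v^h-\lambda^h)(t)-(v-\lambda)(t)\|_{L^2}\to0 .
\]
The excluded times have measure at most $C/\Lambda^2$. So $v^h-\lambda^h\to v-\lambda$ in $L^2_{loc}L^2$, and $\nabla v^h\rightharpoonup\nabla v$. Now (W1) and (W3) follow from their discrete versions.
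\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} \textsc{Allard, W. K.}: On the first variation of a varifold. \emph{Ann. of Math.} {\bf 95}, 417--491 (1972)
\bibitem{DM} \textsc{Delgadino, M. G., Maggi, F.}: Alexandrov's theorem revisited. arXiv:1711.07690
\bibitem{DPM} \textsc{De Philippis, G., Maggi, F.}: Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law. \emph{Arch. Ration. Mech. Anal.} {\bf 216}, 473--568 (2015)
\bibitem{FZ} \textsc{Figalli, A., Zhang, Y. R.-Y.}: Sharp stability of Alexandrov's theorem for $C^1$ domains in the small-excess regime. arXiv:2606.13335
\bibitem{Gr} \textsc{Gr\"uter, M.}: Optimal regularity for codimension one minimal surfaces with a free boundary. \emph{Manuscripta Math.} {\bf 58}, 295--343 (1987)
\bibitem{GJ} \textsc{Gr\"uter, M., Jost, J.}: Allard type regularity results for varifolds with free boundaries. \emph{Ann. Scuola Norm. Sup. Pisa} {\bf 13}, 129--169 (1986)
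\bibitem{Ha} \textsc{Had\v zi\'c, M.}: Orthogonality conditions and asymptotic stability in the Stefan problem with surface tension. arXiv:1101.5177
\bibitem{HG} \textsc{Had\v zi\'c, M., Guo, Y.}: Stability in the Stefan problem with surface tension (II). arXiv:0905.3600
\bibitem{JMOS} \textsc{Julin, V., Morini, M., Oronzio, F., Spadaro, E.}: A sharp quantitative Alexandrov inequality and applications to volume preserving geometric flows in 3D. arXiv:2406.17691
\bibitem{JMPS} \textsc{Julin, V., Morini, M., Ponsiglione, M., Spadaro, E.}: The asymptotics of the area-preserving mean curvature and the Mullins--Sekerka flow in two dimensions. arXiv:2112.13936
\bibitem{JN} \textsc{Julin, V., Niinikoski, J.}: Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow. arXiv:2005.13800
\bibitem{KM} \textsc{Krummel, B., Maggi, F.}: Isoperimetry with upper mean curvature bounds and sharp stability estimates. \emph{Calc. Var. Partial Differential Equations} {\bf 56} (2017)
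\bibitem{Lu} \textsc{Luckhaus, S.}: Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature. \emph{European J. Appl. Math.} {\bf 1}, 101--111 (1990)
\bibitem{Me} \textsc{Menne, U.}: A sharp lower bound on the mean curvature integral with critical power for integral varifolds. arXiv:2310.01754
\bibitem{MR} \textsc{Montiel, S., Ros, A.}: Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures. In \emph{Differential Geometry}, Longman, 279--296 (1991)
\bibitem{MN} \textsc{Morrey, C. B., Nirenberg, L.}: On the analyticity of the solutions of linear elliptic systems of partial differential equations. \emph{Comm. Pure Appl. Math.} {\bf 10}, 271--290 (1957)
\bibitem{Ou} \textsc{Ouhabaz, E. M.}: \emph{Analysis of Heat Equations on Domains.} Princeton University Press (2005)
\bibitem{PSZ} \textsc{Pr\"uss, J., Simonett, G., Zacher, R.}: Qualitative behavior of solutions for thermodynamically consistent Stefan problems with surface tension. arXiv:1101.3763
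\bibitem{Ra} \textsc{Rauchecker, M.}: Strong solutions to the Stefan problem with Gibbs--Thomson correction and boundary contact. arXiv:2001.06438
\bibitem{Ro} \textsc{R\"oger, M.}: Solutions for the Stefan problem with Gibbs--Thomson law by a local minimisation. \emph{Interfaces Free Bound.} {\bf 6}, 105--133 (2004)
\bibitem{RS} \textsc{Rossi, R., Savar\'e, G.}: Gradient flows of non convex functionals in Hilbert spaces and applications. \emph{ESAIM Control Optim. Calc. Var.} {\bf 12}, 564--614 (2006)
\bibitem{RSS} \textsc{Rossi, R., Segatti, A., Stefanelli, U.}: Global attractors for gradient flows in metric spaces. arXiv:0911.1590
\bibitem{Sa} \textsc{Santilli, M.}: The spherical image of singular varieties of bounded mean curvature. arXiv:1903.10379
\bibitem{Sc} \textsc{Sch\"atzle, R.}: Hypersurfaces with mean curvature given by an ambient Sobolev function. \emph{J. Differential Geom.} {\bf 58}, 371--420 (2001)
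\bibitem{Si1} \textsc{Simon, L.}: \emph{Lectures on Geometric Measure Theory.} Australian National University (1983)
\bibitem{Si2} \textsc{Simon, L.}: Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems. \emph{Ann. of Math.} {\bf 118}, 525--571 (1983)
\end{thebibliography}
\end{document}
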